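\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Dom}{\mathcal{O}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Homoclinic orbits to a $1{:}2$ resonant elliptic fixed point\\ and embedded solitary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two-dimensional gravity--capillary waves on water of finite depth, with Bond number slightly below $1/3$, whose speed lies between the least phase speed of linear waves and the long wave speed. Two linear wave trains then travel at the same speed as the wave, the equilibrium of the reduced spatial dynamics is elliptic, and true solitary waves are not expected. We prove that small solitary waves of finite energy exist if and only if the two wave numbers are in the ratio $1{:}2$, and that there are then infinitely many of them. They decay like $1/|x|$. The proof follows a nonlinear unstable manifold of the elliptic point through an area-preserving return map. If this manifold did not cross the plane of reversibility, a prime end argument would produce a periodic orbit of zero action, and we exclude such an orbit by explicit estimates.
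\end{abstract}

\section{Introduction}

At a $0^2i\omega$ resonance, the equilibrium of a Hamiltonian system with two degrees of freedom has a double zero eigenvalue and a pair of imaginary eigenvalues. It is a saddle-center on one side of the resonance and is elliptic on the other. J\'ez\'equel, Bernard and Lombardi \cite{JBL} studied the saddle-center side, assuming that the Hessian on the elliptic side is definite, and found homoclinic orbits to all the small periodic orbits. As they point out, their theorem covers neither orbits homoclinic to the equilibrium itself nor the indefinite case, which is the one that occurs for water waves. Both are involved in the question that motivates the subject: \emph{can a water wave be truly solitary when its speed is that of a linear wave train?}

We show that it can. The solitary waves are found on the elliptic side, and the indefiniteness of the Hessian is what makes them possible.

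\subsection{Solitary waves with weak surface tension}

In units where the depth $h$ and the speed $c$ equal one, a steady irrotational water wave is a solution of
\begin{equation}\label{WW}
\begin{cases}
\Delta\psi=0 & \text{for } 0<y<1+\eta(x),\\
\psi=0 & \text{on } y=0,\\
\psi=1,\quad \frac12|\nabla\psi|^2+\lambda\eta-b\,\dfrac{\eta''}{(1+\eta'^2)^{3/2}}=\frac12 & \text{on } y=1+\eta(x).
\end{cases}
\end{equation}
Here $\lambda=gh/c^2$, and $b=T/(hc^2)$ is the Bond number, $T$ being the surface tension divided by the density. A \emph{solitary wave} is a nontrivial solution that tends to the uniform flow $\eta=0$, $\psi=y$ as $x\to\pm\infty$. It has \emph{finite energy} if $\eta\in H^1$ and $\nabla(\psi-y)\in L^2$. It is \emph{embedded} if the dispersion relation
\begin{equation}\label{disp}
\kappa\coth\kappa=\lambda+b\kappa^2
\end{equation}
has a simple positive root. Let $0<b<1/3$ and $C(b)=\max_\kappa(\kappa\coth\kappa-b\kappa^2)>1$. There are three regimes.

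For $\lambda>C(b)$, \eqref{disp} has no real root, and many solitary waves are known \cite{IP,BG}. The same is true for $b>1/3$ and $\lambda$ slightly above $1$ \cite{AK,BGT}.

For $\lambda<1$ there is one positive root. This is the saddle-center side of the resonance at $\lambda=1$. There are generalized solitary waves, with small periodic ripples at infinity \cite{Beale,IK,Lombardi}. Sun \cite{Sun} proved that the ripples cannot vanish when $b$ is near $1/3$ and $\lambda$ is near $1$, and the computations of \cite{CVL} indicate the same in a larger range.

For $1<\lambda<C(b)$ there are two simple positive roots $k_1<k_2$. This is the elliptic side. It contains the curve of Wilton ripples \cite{Wilton}, on which $(k_1,k_2)=(k,2k)$:
\begin{equation}\label{wilton}
b=\frac{\tanh k}{3k},\qquad \lambda=\lambda_W(b):=k\coth k-\frac k3\tanh k .
\end{equation}

To our knowledge, no embedded solitary wave of \eqref{WW} was known for any value of the parameters. A common heuristic says that the speeds of linear waves are forbidden to solitary waves. It is a theorem for pure gravity waves \cite{KLW} and for pure capillary waves \cite{IPTT}. Embedded solitons of model equations, reviewed in \cite{CMYK}, are usually homoclinic to a saddle-center and decay exponentially.

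\subsection{Orbits asymptotic to an elliptic equilibrium}

Cherry \cite{Cherry} and Markeev \cite{Markeev} showed that an elliptic equilibrium with indefinite Hessian and frequencies in the ratio $1{:}2$ is in general unstable. Some orbits then tend to it at the rate $1/|x|$; see also \cite{KF}. This is a local statement. Whether the orbits that leave the equilibrium come back is a global question, which the normal form does not decide.

For water waves near $(b,\lambda)=(1/3,1)$, this global question concerns the equation
\begin{equation}\label{model}
u''''+5u''+4u=u^2 .
\end{equation}
After scaling, it is the case $P=5/2$ of $u''''+Pu''+u=u^2$. The homoclinic orbits of this family have been studied at length for $P<2$, where the origin is hyperbolic; see \cite{AT,BGT} and the review \cite{Champneys}. We know of no existence result for $P>2$.

\subsection{Embedded solitary waves at the Wilton resonance}

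Our main result is the following. The word \emph{small} refers to a fixed neighborhood of the uniform flow, specified in Section \ref{sec:ww}.

\begin{thm}\label{thmW}
There exist $b_0<1/3$ and $C_0>0$ such that the following holds for $b_0<b<1/3$ and $1<\lambda<C(b)$.
\begin{enumerate}
\item[(i)] If $\lambda=\lambda_W(b)$, then \eqref{WW} has infinitely many solitary waves of finite energy, distinct up to translation. They are small, with $\sup|\eta|\le C_0k^4$, and $\eta=O(1/|x|)$. One of them is even and satisfies, as $|x|\to\infty$,
\[
\eta(x)=-\frac{a_1\cos(k|x|+\vartheta)+a_2\sin(2k|x|+2\vartheta)}{|x|}+O\Big(\frac{\log|x|}{x^2}\Big),
\]
where $\vartheta\in\R$, and $a_1\sim\frac8{45}k^3$, $a_2\sim\frac4{45}k^3$ as $b\to1/3$.
\item[(ii)] If $\lambda\ne\lambda_W(b)$, then \eqref{WW} has no small solitary wave of finite energy.
\end{enumerate}
\end{thm}

We deduce it from a theorem on vector fields in $\R^4$. Write \eqref{model} as $U'=V_0(U)$, with $U=(u_0,u_1,u_2,u_3)=(u,u',u'',u''')$, and let $S=\operatorname{diag}(1,-1,1,-1)$. Let $V$ be a $C^3$ vector field on the ball $\{|U|<R\}$. We assume that it is reversible,
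\begin{equation}\tag{H1}
V\circ S=-S\circ V,
\end{equation}
that it keeps the exact resonance,
\begin{equation}\tag{H2}
V(0)=0,\qquad DV(0)=DV_0(0),
\end{equation}
and that it is close to the model,
\begin{equation}\tag{H3}
\|V-V_0\|_{C^3}\le\delta .
\end{equation}
For the multiplicity statement we also use
\begin{equation}\tag{H4}
V\text{ has a $C^3$ first integral $H$ with } H(0)=0,\ D^2H(0)\ne0 .
\end{equation}

\begin{thm}\label{thmV}
There exist $R,\delta>0$ such that every $V$ satisfying (H1)--(H3) has a reversible orbit homoclinic to $0$, along which
\begin{equation}\label{tail}
u_0(x)=\frac{\tilde a_1\cos(|x|+\vartheta)+\tilde a_2\sin(2|x|+2\vartheta)}{|x|}+O\Big(\frac{\log|x|}{x^2}\Big),
\end{equation}
where $(\tilde a_1,\tilde a_2)\to(12,6)$ as $V\to V_0$. If (H4) also holds, then $V$ has infinitely many orbits homoclinic to $0$, and $|U(x)|=O(1/|x|)$ along each of them.
\end{thm}

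For $V=V_0$ this gives embedded solitary waves of finite energy for the Kawahara equation $v_t+v_{xxxxx}+5v_{xxx}=(v^2)_x$. We do not know whether the waves of Theorem \ref{thmW} continue along the whole curve \eqref{wilton}, and the theorem says nothing about $\lambda<1$.

The local part of the proof is a version of the classical analysis \cite{Cherry,Markeev}. The global part uses shooting in the zero energy level, in the spirit of \cite{AT,PT}, and an area-preserving return map, as in \cite{JBL}. The fact that small crosscuts at a fixed prime end must meet their images is due to Cartwright and Littlewood \cite{CL} and Mather \cite{Mather}. We combine it with the vanishing of the action on the unstable manifold. The multiplicity comes from a winding phase, as in the cascades of \cite{MHO}. No numerical computation is used.

\subsection{Plan of the paper}

Section \ref{sec:structure} proves Theorem \ref{thmV} from five propositions, which are established in Sections \ref{sec:local} to \ref{sec:action}. Section \ref{sec:ww} proves Theorem \ref{thmW}.

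\section{Structure of the proof of Theorem \ref{thmV}}\label{sec:structure}

\subsection{Normal form and dynamics near the equilibrium}

In this subsection $V$ satisfies (H1)--(H3), with $R\ge1$ and $\delta$ small.

\begin{prop}\label{propNF}
On a neighborhood of $0$ independent of $V$, there are complex coordinates $(A,B)$, depending continuously on $V$, in which $S$ is complex conjugation and
\begin{equation}\label{NF}
A'=iA-i\bar AB+F_1,\qquad B'=2iB+iA^2+F_2 .
\end{equation}
Here $F(0)=0$ and $|DF|\le C(|A|+|B|)^2$, uniformly in $V$. Up to quadratic terms, and up to positive factors which equal $1$ for $V=V_0$,
\begin{equation}\label{lin}
36A=(u_2+4u_0)-i(u_3+4u_1),\qquad 36B=-2(u_2+u_0)+i(u_3+u_1).
\end{equation}
\end{prop}

We write $A=re^{i\theta}$ and $G=\Im(\bar A^2B)$.

\begin{prop}\label{propLoc}
(i) For every small $r_0>0$ there are solutions $U_s=U_{s+1}$, $s\in\R$, with $r(0)=r_0$ and $\theta(0)=-2\pi s$, which satisfy for all $x\le0$
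\begin{equation}\label{Wu}
r'=r^2+O(r^3),\qquad \theta'=1+O(r^2),\qquad B=ire^{2i\theta}+O(r^2).
\end{equation}
The constants are independent of $r_0$, $s$ and $V$. These half orbits fill a graph
\[
B=re^{2i\theta}\big(i+Z(\log r,\theta)\big),\qquad 0<r\le r_0,
\]
where $Z$ is $1$-Lipschitz. As $V\to V_0$, $U_s(0)$ tends to the corresponding point for $V_0$, uniformly in $s$.

(ii) Assume (H4). For $r_1$ small, the set $\N=\{H=0,\ 0<r\le r_1,\ |B|\le2r_1\}$ is a punctured neighborhood of $0$ in $\{H=0\}$, on which $|B|=r+O(r^2)$ and
\begin{equation}\label{near}
r'=\frac Gr+O(r^3),\quad |r'|\le2r^2,\quad |G|\le2r^3,\quad G'\ge2r^4,\quad \theta'\ge\frac12 .
\end{equation}
In particular, along an orbit segment in $\N$,
\begin{equation}\label{chet}
G(x_2)-G(x_1)\ge\tfrac13\,|r(x_2)^3-r(x_1)^3|\qquad\text{for } x_1\le x_2 .
\end{equation}
\end{prop}

Both propositions are proved in Section \ref{sec:local}. By \eqref{Wu}, as $x\to-\infty$,
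\begin{equation}\label{asym}
1/r=|x|+O(\log|x|),\qquad \theta=x+\text{const}+O(1/|x|).
\end{equation}
Moreover $x=0$ is the first time at which $U_s$ reaches $r=r_0$. So values of $s$ that differ modulo $1$ give different orbits.

\subsubsection*{The strategy}
If $U_s$ meets $\operatorname{Fix}S=\{u_1=u_3=0\}$, it is homoclinic by reversibility. For the model equation, the orbits $U_s$ trace a single curve on a suitable section, and this curve starts in $\{u_3<0\}$. We show that it reaches $\{u_3>0\}$. Such a change of sign survives perturbation. Until Subsection \ref{sub:end} we take $V=V_0$.

\subsection{The first return map of the model}

Equation \eqref{model} has the first integral
\[
H=2u'u'''-u''^2+5u'^2+4u^2-\tfrac23u^3 .
\]
It is the Hamiltonian system of $-H/2$ for the symplectic form $d\alpha$, where
\[
\alpha=u''\,du'-(u'''+5u')\,du .
\]
For $u<6$ let $g(u)=2u\sqrt{1-u/6}$, so that $g^2=4u^2-\frac23u^3$. Define
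\[
\M=\{H=0,\ u<6\}\setminus\{0\},\qquad \Sigma=\{U\in\M:\ u'=0,\ u''=g(u)\}.
\]
Then $\M$ is a three-dimensional manifold without equilibria, and $\Sigma$ is closed in $\M$. We use $u$ and $j=u'''$ as coordinates on $\Sigma$, which becomes the half plane $\{u<6\}$ with the origin removed. On $\Sigma$ we have $\alpha=-j\,du$.

\begin{prop}\label{propRet}
\begin{enumerate}
\item[(i)] The flow on $\M$ is transverse to $\Sigma$. Along an orbit segment in $\M$, the crossing times are the zeros of a nontrivial solution of $p''+Q(u)p=0$, where $Q$ is smooth, $Q(0)=\frac14$ and $Q(u)\ge\frac14+\frac u6$.
\item[(ii)] There is $\ell_0$ such that every orbit segment in $\M$ of duration $\ell_0$ meets $\Sigma$.
\item[(iii)] A solution starting in $\M$ either stays in $\M$ for all positive times or reaches $u=6$ at a first time $x_1$. In the second case $u>6$ just after $x_1$, and $u'(x_1)=0$ implies $u'''(x_1)>0$.
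\item[(iv)] The orbits in $\{H=0\}$ that are defined on $\R$ and satisfy $u\le6$ fill a compact subset of $\{u<6\}$.
\end{enumerate}
\end{prop}

The proof is in Section \ref{sec:return}. Let $\Dom\subset\Sigma$ be the open set of points whose orbit returns to $\Sigma$ without leaving $\M$. The first return map $\Psi:\Dom\to\Sigma$ is smooth and injective, and it preserves $du\wedge dj$. For $z\in\Dom$, the \emph{action} $\Act(z)$ is the integral of $\alpha$ along the orbit from $z$ to $\Psi(z)$.

\subsubsection*{The unstable curve}
By \eqref{lin}, on $\Sigma$ near the origin we have $36A=6u-ij+O(r^2)$, and
\begin{equation}\label{onSigma}
B=-A+O(r^2),\qquad j=-36\,G/r^2+O(r^2).
\end{equation}
Fix $r_0$ small. By \eqref{Wu} and \eqref{onSigma}, for $x\le0$ the orbit $U_s$ can cross $\Sigma$ only when $\theta=\pi/2+O(r_0)$ modulo $2\pi$. By Proposition \ref{propRet}(i) and Sturm comparison, crossings occur at intervals of $2\pi+O(r_0)$. So there is exactly one crossing per turn of $\theta$, and $j<0$ at each of them.

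For $s\le-1$, let $x(s)<0$ be the crossing time at which the lifted angle $\theta$ is close to $\pi/2$, and put $\gamma(s)=U_s(x(s))$. Then
\[
\gamma(s+1)=\Psi(\gamma(s))
\]
for $s\le-2$. We use this relation to extend $\gamma(s)$ and $x(s)$ to a maximal interval $(-\infty,s^*)$. Both are locally Lipschitz, by transversality. The curve $\gamma$ is injective, since the orbits $U_s$, $s\in[0,1)$, are distinct and not periodic. Finally $\gamma(s)\to0$ as $s\to-\infty$.

\subsection{Invariant rays and periodic orbits}

The next two propositions will show that $\gamma$ cannot stay forever in the lower half plane. The first one uses only the fact that $\Psi$ is smooth, injective and symplectic.

\begin{prop}\label{propRay}
Assume that $s^*=\infty$ and that $\gamma$ is bounded and lies in $\{j\le0\}$. Let $K=\bigcap_s\overline{\gamma([s,\infty))}$. Assume that $K\subset\Dom$ and that $K$ is disjoint from $\{0\}\cup\gamma(\R)$. Then there is a sequence $s_n\to\infty$ with
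\[
|\gamma(s_n+1)-\gamma(s_n)|\to0,\qquad \int_{\gamma([s_n,s_n+1])}j\,du\to0 .
\]
\end{prop}

\begin{prop}\label{propAct}
If $\Psi(z)=z$, then $\Act(z)\ne0$.
\end{prop}

They are proved in Sections \ref{sec:ray} and \ref{sec:action}.

\subsection{The unstable curve crosses the axis of symmetry}

\begin{prop}\label{propCross}
There is $s<s^*$ such that $j(\gamma(s))>0$.
\end{prop}

\begin{proof}
Suppose that $j\le0$ along $\gamma$.

\textbf{Step 1. $s^*=\infty$.} Otherwise $z=\gamma(s^*-1)$ is not in $\Dom$. By Proposition \ref{propRet}(ii) and (iii), the orbit $U$ starting at $z$ reaches $u=6$ at a time $x_1$, without meeting $\Sigma$ on $(0,x_1)$, and then enters $\{u>6\}$. Let $s\uparrow s^*$. The orbit of $\gamma(s-1)$ returns to $\Sigma$ before reaching $u=6$, so its return time is at most $x_1+o(1)$. It is at least $x_1-o(1)$, because $\Sigma$ is closed in $\M$ and transverse to the flow. Hence $\gamma(s)\to U(x_1)$. This gives $u'(x_1)=0$, and so $j(\gamma(s))\to u'''(x_1)>0$, a contradiction.

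Thus each $U_s$ crosses $\Sigma$ infinitely often in forward time without leaving $\M$. The crossing times are zeros of the analytic function $u'$, so they cannot accumulate at a time where $u=6$. Hence $U_s$ stays in $\M$ for all $x\in\R$, and its crossings are the points $\gamma(s+n)$, $n\in\mathbb Z$. By Proposition \ref{propRet}(ii) and (iv), $\gamma$ is bounded and its limit set $K$ satisfies $K\setminus\{0\}\subset\Dom$.

\textbf{Step 2. $K$ is disjoint from $\{0\}\cup\gamma(\R)$.} Suppose that $\gamma(s_n)\to0$ with $s_n\to\infty$. Fix a small $\varrho<\min(r_0,r_1)$. Follow the orbit of $\gamma(s_n)$ backwards in $\N$ until $r=\varrho$. This happens because the orbit had $r=r_0$ at an earlier time. Since $|r'|\le2r^2$, the duration of this segment tends to infinity with $n$, and $r\ge\varrho/2$ during its first $\ell_0$ units of time. During that time the orbit crosses $\Sigma$. At this crossing \eqref{chet} gives $G\le-\frac13r^3+o(1)$ as $n\to\infty$. By \eqref{onSigma}, $j\ge12r-O(r^2)-o(1)>0$ there, a contradiction.

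So $0\notin K$. Hence $K\subset\Dom$ and $\Psi(K)=K$. If $\gamma(s)\in K$, then $\gamma(s-n)\in K$ for all $n\ge0$ by injectivity of $\Psi$, and this would give $0\in K$.

\textbf{Step 3. The action along $\gamma$.} The map $(s,x)\mapsto U_s(x)$ is locally Lipschitz on the cylinder $(\R/\mathbb Z)\times\R$. It pulls $d\alpha$ back to zero, because its image consists of orbits in one energy level. So $\alpha$ has the same integral over all Lipschitz loops that go once around the cylinder in a given direction. By Proposition \ref{propLoc}(i), the loop on which $r$ has a small constant value has length $O(r)$, and the integral over it is $O(r^2)$. The common value is therefore zero. Apply this to the loop formed by $\gamma([s,s+1])$ and the orbit segment joining its ends. We get
\[
\Act(\gamma(s))=-\int_{\gamma([s,s+1])}j\,du .
\]

\textbf{Step 4. Conclusion.} Take $s_n$ from Proposition \ref{propRay}, and let $z\in K$ be a limit point of $\gamma(s_n)$. Then $\Psi(z)=z$ and $\Act(z)=0$. This contradicts Proposition \ref{propAct}.
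\end{proof}

\subsection{Proof of Theorem \ref{thmV}}\label{sub:end}

\textbf{Existence.} The curve $\gamma$ avoids the origin and passes from $j<0$ to $j>0$. So for small $\epsilon>0$ there is an interval $[s_1,s_2]$ on which $|j|\le\epsilon$ and $u\ne0$, with $j(\gamma(s_1))=-\epsilon$ and $j(\gamma(s_2))=\epsilon$. For $s$ in this interval, $x(s)$ is a simple zero of the component $u_1$ of $U_s$, since $u''=g(u)\ne0$ there. Choose $R\ge1$ larger than the supremum of $|U_s(x)|$ over $s\in[s_1,s_2]$ and $x\le x(s)$.

Now let $V$ satisfy (H1)--(H3), and let $U_s$ denote its solutions from Proposition \ref{propLoc}. If $\delta$ is small, the component $u_1$ of $U_s$ has a simple zero near $x(s)$, which depends continuously on $s\in[s_1,s_2]$. At this zero, $u_3$ is negative for $s=s_1$ and positive for $s=s_2$. So some orbit $U_{s_0}$ meets $\operatorname{Fix}S$. It is a reversible homoclinic orbit in $\{|U|<R\}$. After a translation of $x$, \eqref{tail} follows from \eqref{Wu} and \eqref{asym}, because \eqref{lin} gives $u_0=12\Re A+6\Re B$.

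\textbf{Decay.} Assume (H4) from now on. A nonzero orbit that tends to $0$ as $x\to+\infty$ eventually lies in $\N$. Letting $x_2\to\infty$ in \eqref{chet} gives $G\le-r^3/3$. Hence $r'\le-r^2/4$ for large $x$, and $r=O(1/x)$. The limit $x\to-\infty$ is symmetric.

\textbf{Multiplicity.} Suppose that there are only finitely many homoclinic orbits. Then $U_s$ is not homoclinic for $s>s_0$ close to $s_0$. Choose $x_0$ such that $U_{s_0}$ lies in $\N$, with $r<r_1/2$, for $x\ge x_0$. Then $G<0$ along $U_{s_0}$ for $x\ge x_0$.

For $s>s_0$ close to $s_0$, the point $U_s(x_0)$ also lies in $\N$, with $r<r_1/2$ and $G<0$. As long as $G\le0$, \eqref{near} and \eqref{chet} give $r(x)^3\le7r(x_0)^3<r_1^3$, so the orbit stays in $\N$. If $G$ stayed negative forever, then $r^4$ would be integrable and $U_s$ would be homoclinic. So $G$ vanishes at a first time $X(s)>x_0$. This time is continuous in $s$ because $G'>0$, and it tends to infinity as $s\downarrow s_0$.

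Since $\theta'\ge\frac12$, the lifted angle $\theta(X(s))$ is a continuous function of $s$ that tends to infinity. It therefore lies in $\pi\mathbb Z$ for values of $s$ arbitrarily close to $s_0$. For these, $A(X(s))$ is real and nonzero, and $G=0$ shows that $B(X(s))$ is real. So $U_s$ meets $\operatorname{Fix}S$ and is homoclinic. This contradiction proves the theorem. \qed

\section{Local dynamics: proof of Propositions \ref{propNF} and \ref{propLoc}}\label{sec:local}

\subsection{The normal form}

In the linear coordinates \eqref{lin}, $S$ is complex conjugation and \eqref{model} reads
\[
A'=iA-\tfrac i{36}u^2,\qquad B'=2iB+\tfrac i{36}u^2,\qquad u=6(A+\bar A)+3(B+\bar B).
\]
The only resonant quadratic monomials are $\bar AB$ in the first equation and $A^2$ in the second. Their coefficients are $-i$ and $i$.

For general $V$, (H1) says that all the quadratic coefficients are imaginary. The usual quadratic change of variables that removes the nonresonant monomials then has real coefficients, so it commutes with $S$. The two resonant coefficients are imaginary and close to $-i$ and $i$. Multiplying $A$ and $B$ by positive factors close to $1$ makes them equal to $-i$ and $i$. Taylor's formula gives the bound on $F$. This proves Proposition \ref{propNF}.

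\subsection{The unstable manifold}

Put $\rho=\log r$ and $B=re^{2i\theta}(i+\zeta)$, with $\zeta=\zeta_1+i\zeta_2$ and $\theta\in\R$. On the convex set $\mathcal D=\{\rho\le\log r_0,\ |\zeta|\le d\}$, system \eqref{NF} becomes
\begin{equation}\label{blow}
\begin{aligned}
\rho'&=r(1+\zeta_2)+O(r^2),\\
\theta'&=1-r\zeta_1+O(r^2),\\
\zeta'&=r\big(-3\zeta_1-2i\zeta_2+\zeta(2i\zeta_1-\zeta_2)\big)+O(r^2).
\end{aligned}
\end{equation}
The first derivatives of the remainders in $(\rho,\theta,\zeta)$ are also $O(r^2)$. Fix $d$ small, and take $r_0$ small compared with $d$. Then, in $\mathcal D$,
\begin{equation}\label{inflow}
\tfrac12r^2\le r'\le2r^2,\qquad |\zeta|'\le-r|\zeta|+Cr^2 .
\end{equation}

\textbf{Step 1. Existence.} In backward time an orbit can leave $\mathcal D$ only through $|\zeta|=d$, and it crosses this set transversally at every point. Fix the initial values of $\rho$ and $\theta$. If the backward orbits of all the points of the disc $|\zeta|\le d$ left $\mathcal D$, the exit value of $\zeta$ would retract the disc onto its boundary. So at least one backward orbit stays in $\mathcal D$. Along it $r\to0$ and $r\ge(r(0)^{-1}+2|x|)^{-1}$, so $\int_{-\infty}^0r\,dx=\infty$.

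\textbf{Step 2. Uniqueness and Lipschitz bound.} Take two backward orbits that stay in $\mathcal D$. Let $\xi\in\R^2$ be the difference of their components $(\rho,\theta)$, and let $w\in\R^2$ be the difference of their components $\zeta$. The mean value formula gives
\[
(\xi,w)'=\bar r\,\Big[(\xi_1+w_2,\,-w_1,\,-3w_1,\,-2w_2)+O\big((d+r_0)|(\xi,w)|\big)\Big],
\]
where $\bar r$ lies between the two values of $r$. Let $P=|w|^2-|\xi|^2$. Wherever $P\ge0$,
\[
-\tfrac12P'\ge\bar r\,\big(2|w|^2-|\xi||w|-C(d+r_0)|w|^2\big)\ge\tfrac12\bar rP .
\]
If $P(0)>0$, then $P\to\infty$ as $x\to-\infty$, which is impossible since $P\le4d^2$. Hence $|w(0)|\le|\xi(0)|$.

So the points whose backward orbit stays in $\mathcal D$ form the graph of a $1$-Lipschitz function $\zeta=Z(\rho,\theta)$, which is $2\pi$-periodic in $\theta$. By \eqref{inflow}, their forward orbits stay on this graph until $r=r_0$. This defines the solutions $U_s$. The property of staying in $\mathcal D$ passes to the limit as $V\to V_0$, so uniqueness gives the convergence of $U_s(0)$.

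\textbf{Step 3. Asymptotics.} Integrate the second inequality of \eqref{inflow} from $-\infty$. Since $r$ is increasing and not integrable, this gives $|\zeta|\le Cr$. Now \eqref{Wu} follows from \eqref{blow}.

\subsection{The zero energy level}

Since $DV(0)$ is invertible, $DH(0)=0$. The quadratic part of $H$ is invariant under the linear flow, so it equals $h_1|A|^2+h_2|B|^2$. With $n=|A|+|B|$, system \eqref{NF} gives
\[
(|A|^2)'=2G+O(n^4),\qquad (|B|^2)'=2G+O(n^4),
\]
\[
G'=|A|^4+2|A|^2|B|^2+O(n^5).
\]
Averaging the cubic terms of $H'=0$ over the linear flow, we obtain $h_1+h_2=0$. By (H4), $h_1\ne0$. Hence $|B|=r+O(r^2)$ on $\{H=0\}$ near the origin, and \eqref{near} follows. Finally $G'\ge2r^4\ge r^2|r'|$, which gives \eqref{chet}. \qed

\section{The first return map: proof of Proposition \ref{propRet}}\label{sec:return}

\textbf{Proof of (i).} Let $Q=\frac54-\frac12g'(u)$ and $\widetilde Q=\frac54+\frac12g'(u)$, where $g'=dg/du$, and put
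\[
N=\begin{pmatrix}u'&\frac12(u''-g)\\[2pt] \frac12(u''+g)&\frac12u'''+\frac54u'\end{pmatrix}.
\]
We have $\det N=H/4$, and $N$ vanishes only at $U=0$. So $N$ has rank one on $\M$. Using $gg'=4u-u^2$, one checks entry by entry that along solutions
\[
N'=\begin{pmatrix}0&1\\-Q&0\end{pmatrix}N+N\begin{pmatrix}0&-\widetilde Q\\1&0\end{pmatrix}.
\]
By uniqueness for this linear equation,
\[
N=\begin{pmatrix}p\\p'\end{pmatrix}\begin{pmatrix}q&q'\end{pmatrix},\qquad p''+Qp=0,\qquad q''+\widetilde Qq=0,
\]
with $p$ and $q$ nontrivial. The orbit is in $\Sigma$ exactly when the first row of $N$ vanishes, that is, when $p=0$. The ratio $p/p'$ is determined by the range of $N$, so it is a smooth function on $\M$ near $\Sigma$. Its derivative along the flow equals $1$ on $\Sigma$, which proves transversality.

We have $g'(u)=3(1-u/6)^{1/2}-(1-u/6)^{-1/2}$. This function is concave, so it lies below its tangent $2-u/3$ at $u=0$. Hence $Q\ge\frac14+\frac u6$.

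\medskip
\textbf{Proof of (ii).} Suppose that an orbit lies in $\M$ on $[0,\ell]$ and does not meet $\Sigma$ on $(0,\ell)$. Then $p$ has no zero in $(0,\ell)$, and Sturm theory gives
\begin{equation}\label{sturm}
\int_0^\ell\varphi'^2\ge\int_0^\ell\Big(\frac14+\frac u6\Big)\varphi^2\qquad\text{for all }\varphi\in H^1_0(0,\ell).
\end{equation}
Let $\ell\ge1$, $\varphi=\sin^4(\pi x/\ell)$ and $\chi=\varphi^2$. Then $|\chi''''+5\chi''|\le C\ell^{-2}\varphi$. By \eqref{model},
\[
4\int u\chi=\int u^2\varphi^2-\int u(\chi''''+5\chi'')\ge-C\ell^{-3}.
\]
So \eqref{sturm} gives $C/\ell\ge c\ell-C\ell^{-3}$ with absolute constants $c,C>0$. This bounds $\ell$.

\medskip
\textbf{Proof of (iii).} By variation of constants,
\begin{equation}\label{duhamel}
u(x)=u_{\rm lin}(x)+\int_{x_0}^xE(x-y)\,u(y)^2\,dy,\qquad E(t)=\tfrac13\sin t\,(1-\cos t),
\end{equation}
where $u_{\rm lin}$ solves the linearized equation. Since $E\ge0$ on $[0,\pi]$, a solution is bounded below near a finite end of its interval of existence. If also $u<6$, then \eqref{duhamel} bounds $U$. So there is no blow-up while $u<6$.

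Suppose that $u(x_1)=6$ and $u'(x_1)=0$. Then $H=0$ gives $u''(x_1)=0$, and \eqref{model} gives $u''''(x_1)=12$. If $u'''(x_1)\le0$, then $u>6$ just before $x_1$. So at a first arrival at $u=6$, either $u'>0$, or $u'=u''=0$ and $u'''>0$. In both cases $u>6$ just afterwards.

\medskip
\textbf{Proof of (iv).} Let $u$ be a solution on $\R$. Take $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Testing \eqref{model} with $\varphi^8$ gives $\int u^2\varphi^8\le C\int|u|\varphi^4$, so $\int_{-1}^1u^2\le C$. The integral term in \eqref{duhamel}, with $x_0=0$, is then bounded in $C^3([-1,1])$. Hence $u_{\rm lin}$ is bounded in $L^2(-1,1)$, and therefore in $C^3$, as it lies in a finite-dimensional space. By translation, $|U|\le C$ on $\R$, with $C$ independent of the solution.

The set in (iv) is thus bounded, and it is closed by continuous dependence. The computation in (iii) shows that $6$ cannot be a local maximum of $u$ when $H=0$. So this set lies in $\{u<6\}$. \qed

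\section{Invariant rays: proof of Proposition \ref{propRay}}\label{sec:ray}

We use two classical facts about a conformal map $f$ of the unit disc $\D$ onto a simply connected domain with bounded boundary \cite[Chapter 2]{Pom}. By Carath\'eodory's theorem, $f$ induces a homeomorphism from $\overline\D$ onto the domain completed by its prime ends. By Wolff's lemma, for each $e\in\partial\D$ there are radii $\epsilon_n\downarrow0$ such that the length of $f(\D\cap\{|w-e|=\epsilon_n\})$ tends to zero.

\textbf{Step 1. Short crosscuts.} The set $K$ is compact and connected, and $\Psi(K)=K$. Let $\Gamma=\{0\}\cup\gamma(\R)$, and let $\Omega_0$ be the component of the complement of $K$ in the Riemann sphere that contains $\Gamma$. It is simply connected. It contains $\infty$, because the half line $\{u=0,\ j\ge0\}$ avoids $K$. The ray $\Gamma$ is properly embedded in $\Omega_0$. By the Schoenflies theorem, $\Omega=\Omega_0\setminus\Gamma$ is simply connected, and $\gamma$ has a left bank and a right bank in $\Omega$.

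Let $f:\D\to\Omega$ be conformal. The two banks and the tip $0$ correspond to an open arc $I$ of $\partial\D$. The map $f$ extends continuously to $I$, and $f(w)$ can approach a point of $\Gamma$ only when $w$ approaches a point of $I$. Let $e$ be the end of $I$ that corresponds to $s\to\infty$ along the left bank. With the radii from Wolff's lemma, put
\[
\sigma_n=f(\D\cap\{|w-e|=\epsilon_n\}),\qquad D_n=f(\D\cap\{|w-e|<\epsilon_n\}).
\]
One end of the open arc $\sigma_n$ is a point $\gamma(s_n)$ of the left bank, and $s_n\to\infty$. The domain $D_n$ borders the left bank exactly along $s>s_n$. The domains $D_n$ decrease to the empty set, and their closures decrease to a subset of $K$. So their areas tend to zero, and $\overline{D_n}\subset\Dom$ for large $n$. The lengths of $\sigma_n$ and $\Psi(\sigma_n)$ tend to zero.

\textbf{Step 2. $\sigma_n$ meets $\Psi(\sigma_n)$.} The map $\Psi$ preserves the orientations of the plane and of $\gamma$, so it preserves the left bank. It is injective, omits $0$, and maps $\gamma(\R)\cup K$ onto itself. So the connected set $\Psi(D_n\cup\sigma_n)$ avoids $\Gamma\cup K$, and hence lies in $\Omega$. The arc $\Psi(\sigma_n)$ starts from the left bank at $\gamma(s_n+1)$, so its initial part lies in $D_n$.

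Suppose that it does not meet $\sigma_n$. Then $\Psi(\sigma_n)\subset D_n$. The boundary of $\Psi(D_n)$ in $\Omega$ is $\Psi(\sigma_n)$. The connected set $\Omega\setminus D_n$ avoids this boundary and contains $\infty$, so it is disjoint from $\Psi(D_n)$. Thus $\Psi(D_n)\subset D_n$. But $\Psi(D_n)$ misses the points of $D_n$ close to the left bank at $\gamma(s_n+\frac12)$. This contradicts the preservation of area.

\textbf{Step 3. Conclusion.} Follow $\Psi(\sigma_n)$ from $\gamma(s_n+1)$ to its first point on $\sigma_n$, and then follow $\sigma_n$ to $\gamma(s_n)$. This gives an arc $\tau_n\subset D_n\cup\sigma_n$ whose length tends to zero. In particular $|\gamma(s_n+1)-\gamma(s_n)|\to0$.

Both ends of $\tau_n$ are on the left bank. Pulling back by $f$, we see that the rectifiable Jordan curve $\gamma([s_n,s_n+1])\cup\tau_n$ bounds a subdomain of $D_n$. By Green's formula,
\[
\Big|\int_{\gamma([s_n,s_n+1])}j\,du\Big|\le\operatorname{area}(D_n)+C\operatorname{length}(\tau_n)\longrightarrow0 .
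\]
This proves the proposition. \qed

\section{No fixed point has zero action: proof of Proposition \ref{propAct}}\label{sec:action}

Suppose that $\Psi(z)=z$ and $\Act(z)=0$. Let $u$ be the solution with $U(0)=z$, and let $2\pi/\omega$ be its return time. It is periodic and not constant. We write $\av{\cdot}$ for the mean over a period, and
\[
u=\sum_{n\in\mathbb Z}c_ne^{in\omega x},\qquad m=c_0,\qquad L(\kappa)=(\kappa^2-1)(\kappa^2-4).
\]
By \eqref{model}, the Fourier coefficients of $u^2$ are $L(n\omega)c_n$.

\subsection{Integral identities}

Averaging \eqref{model} gives $\av{u^2}=4m$, so $m>0$. The condition $\Act(z)=0$, the mean of \eqref{model} multiplied by $u$, and the mean of $H=0$ give respectively
\begin{gather*}
\av{2u''^2-5u'^2}=0,\qquad \av{u''^2-5u'^2+4u^2-u^3}=0,\\
\av{-3u''^2+5u'^2+4u^2-\tfrac23u^3}=0 .
\end{gather*}
Solving these relations, we find
\begin{equation}\label{mom}
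\av{u^3}=0,\qquad \av{u^2}=4m,\qquad \av{u'^2}=\tfrac{32}5m,\qquad \av{u''^2}=16m .
\end{equation}
Since $\av{u''^2}\ge\omega^2\av{u'^2}$, we have $\omega^2\le5/2$.

Next let $X=\av{u^2u''''}=2\av{uu''^2}$ and $Y=\av{u^2u''}=-2\av{uu'^2}$. Multiply \eqref{model} by $u^2$ and $H=0$ by $u$, and take means. As $\av{uu'u'''}=-\av{uu''^2}$ and $\av{u^3}=0$, we get
\[
X+5Y=\av{u^4},\qquad -\tfrac32X-\tfrac52Y=\tfrac23\av{u^4}.
\]
Hence $13X+35Y=0$, that is,
\begin{equation}\label{third}
\sum_{n\ge1}n^2\,(13n^2\omega^2-35)\,L(n\omega)\,|c_n|^2=0 .
\end{equation}

\subsection{The case $\omega\ge1$}

Here $13\omega^2-35<0$ and $L(\omega)\le0$. For $n\ge2$ we have $13n^2\omega^2-35>0$ and $L(n\omega)\ge0$. So all the terms of \eqref{third} are nonnegative, and $L(n\omega)c_n=0$ for all $n\ne0$. Then $u^2$ is constant, a contradiction.

\subsection{The case $\omega<1$}

\textbf{Step 1. A bound on the period.} The orbit does not meet $\Sigma$ on $(0,2\pi/\omega)$. Inequality \eqref{sturm} with $\varphi=\sin(\omega x/2)$ gives
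\[
\omega^2\ge1+\tfrac23(m-\Re c_1)\ge1+\tfrac23\big(m-\sqrt{2m}\big)\ge\tfrac23,
\]
since $2|c_1|^2\le\av{u^2}=4m$. Thus $\omega^{-2}=1+t$ with $0<t\le\frac12$.

\textbf{Step 2. The sizes of the harmonics.} Let $f_n=2|c_n|^2/m$ for $n\ge1$. By \eqref{mom},
\[
\sum f_n=4-m,\qquad \sum n^2f_n=\tfrac{32}5(1+t),\qquad \sum n^4f_n=16(1+t)^2 .
\]
Therefore
\[
J:=\sum_{n\ge3}(n^2-1)(n^2-4)f_n=16t^2-4m .
\]
This shows that
\begin{equation}\label{high}
\sqrt m\le2t,\qquad \sum_{n\ge3}f_n\le\frac J{40}\le\frac1{10}.
\end{equation}
For $n\ge3$ we have $n^2\le\frac95(n^2-4)$. Hence
\begin{align*}
12f_2&\ge\sum_{n\ge1}n^2(n^2-1)f_n-\tfrac95J\\
&\ge16(1+t)^2-\tfrac{32}5(1+t)-\tfrac{144}5t^2=\tfrac{48}5+\tfrac{64}5\,t(2-t).
\end{align*}
So $f_2\ge\frac45$, and then $f_1\le\frac{16}5$.

\textbf{Step 3. The equation of the second harmonic.} It reads
\begin{equation}\label{second}
\big(L(2\omega)-2m\big)c_2=c_1^2+2\sum_{n\ge1}\bar c_n\,c_{n+2}.
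\end{equation}
By \eqref{high} and the Cauchy--Schwarz inequality, the modulus of the right side is at most
\[
m\Big(\tfrac12f_1+\sum_{n\ge1}\sqrt{f_nf_{n+2}}\Big)\le m\Big(\tfrac85+\sqrt{\tfrac25}\Big).
\]
For the left side, note that
\[
(3-t)-2(1-t)(1+t)^2=(1-t)(1-2t)+2t^3\ge0 .
\]
Since $t(1-t)$ increases on $[0,\frac12]$ and $t\ge\sqrt m/2$, it follows that
\[
-L(2\omega)=\frac{4t(3-t)}{(1+t)^2}\ge8t(1-t)\ge4\sqrt m-2m .
\]
Also $|c_2|\ge\sqrt{2m/5}$. So the modulus of the left side of \eqref{second} is at least $4m\sqrt{2/5}$. We conclude that $3\sqrt{2/5}\le8/5$, that is $90\le64$, which is false. \qed

\section{Back to water waves: proof of Theorem \ref{thmW}}\label{sec:ww}

\subsection{Reduction to an equation of order four}

We use the center manifold reduction at $(b,\lambda)=(1/3,1)$ of Buffoni, Groves and Toland \cite{BGT}, which rests on the work of Kirchg\"assner \cite{Kirch} and Mielke \cite{Mielke}.

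\begin{thm}[\cite{BGT}]\label{thmCM}
Problem \eqref{WW} can be written as a reversible Hamiltonian evolution equation in $x$, on a Sobolev space of functions of the cross-section, with $\eta$ as one of the coordinates. For $(b,\lambda)$ near $(1/3,1)$, it has a locally invariant four-dimensional manifold through the uniform flow, with the following properties.
\begin{enumerate}
\item[(a)] The manifold has any prescribed finite smoothness, jointly with the parameters. At $(1/3,1)$ it is tangent to the generalized kernel of the linearized equation.
\item[(b)] It contains every solution that remains, for all $x\in\R$, in a certain neighborhood of the uniform flow, independent of $(b,\lambda)$.
\item[(c)] The flow on it is Hamiltonian and reversible under $x\mapsto-x$. Its eigenvalues at the uniform flow are the numbers $i\kappa$, where $\kappa$ runs over the four complex roots of \eqref{disp} near $0$.
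\end{enumerate}
\end{thm}

The solutions in (b) are those that we call small.

The functions $\eta,\eta',\eta'',\eta'''$ are local coordinates on this manifold. It is enough to check this for the linearized flow at $(1/3,1)$, whose solutions are polynomials of degree at most three in $x$. If the four quantities vanish at $x=0$, then $\eta\equiv0$. The perturbation of $\psi$ is then harmonic in the strip, grows polynomially and vanishes on both sides. So it is zero.

Let $b$ be close to $1/3$ and $1<\lambda<C(b)$. Then $\lambda$ is close to $1$, and the four small roots are $\pm k_1,\pm k_2$. The reduced flow therefore takes the form
\begin{equation}\label{red}
\eta''''+(k_1^2+k_2^2)\eta''+k_1^2k_2^2\,\eta=\Phi(\eta,\eta',\eta'',\eta''';b,\lambda).
\end{equation}
The function $\Phi$ is $C^4$ on a fixed neighborhood of $(0;1/3,1)$. It is invariant under $S$, and it vanishes together with its first derivatives when its first four arguments are zero.

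\subsection{Proof of (i)}

On the curve \eqref{wilton}, $k\to0$ as $b\to1/3$, and $\lambda=1+\frac4{45}k^4+O(k^6)$. Let $\nu$ be the coefficient of $\eta^2$ in $\Phi$ at $(1/3,1)$. To compute it, observe that \eqref{WW} has a second uniform flow $\psi=y/(1+\eta_*)$, where
\[
\frac1{2(1+\eta_*)^2}+\lambda\eta_*=\frac12,\qquad \eta_*\sim-\frac23(\lambda-1)\sim-\frac8{135}k^4 .
\]
By Theorem \ref{thmCM}(b), it is an equilibrium of \eqref{red}. So $4k^4=(\nu+o(1))\eta_*$, which gives $\nu=-135/2$.

Now set
\[
\eta(x)=-\tfrac2{135}\,k^4\,u(kx).
\]
Equation \eqref{red} becomes
\[
u''''+5u''+4u=u^2+\Phi_k(U),\qquad \Phi_k(0)=0,\quad D\Phi_k(0)=0 .
\]
By Taylor's formula, $\Phi_k\to0$ in $C^3$ on $\{|U|<R\}$ as $k\to0$. So (H1)--(H3) hold for small $k$. The reduced Hamiltonian gives (H4): its Hessian is nonzero because the linearized vector field is nonzero.

Theorem \ref{thmV} now gives infinitely many homoclinic orbits in $\{|U|<R\}$. They are solitary waves of \eqref{WW}, distinct up to translation, with $\sup|\eta|\le\frac2{135}Rk^4$. On the center manifold, the distance from the uniform flow in the phase space is $O(|U|)=O(1/|x|)$, so the energy is finite. The expansion of the even wave is \eqref{tail} in the original variables.

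\subsection{Proof of (ii)}

If $\lambda\ne\lambda_W(b)$, then $0<k_1<k_2$ and $k_2\ne2k_1$. No quadratic monomial of \eqref{red} is resonant, so there are local coordinates in which
\[
A'=ik_1A+O(\varrho^3),\qquad B'=ik_2B+O(\varrho^3),\qquad \varrho^2=|A|^2+|B|^2 .
\]
A small solitary wave is a nonzero solution of \eqref{red} that tends to $0$. For large $x$ it satisfies $|(\varrho^2)'|\le C\varrho^4$, and so $\varrho(x)^2\ge c/x$ with $c>0$.

The $L^2(0,1)$ norm of $\eta$ is a norm on the four-dimensional space of solutions of the linearization of \eqref{red}. Hence $\int_x^{x+1}\eta^2\ge c'\varrho(x)^2$ for large $x$, with $c'>0$. Summing over integers $x$, we find that $\eta\notin L^2$. \qed

\end{document}
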